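\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\G{\mathcal G}\def\N{\mathcal N}\def\T{\mathcal T}\def\cR{\mathcal R}
\def\X{\mathcal X}\def\Y{\mathcal Y}\def\cZ{\mathcal Z}\def\cS{\mathcal S}
\def\K{\mathcal K}\def\cL{\mathcal L}\def\ls{\lesssim}
\DeclareMathOperator{\dv}{div}

\title[Planar stationary flows with critical decay]{Stationary Navier-Stokes flows in $\R^2$ with critical decay: a sharp threshold, and large radial flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which small, localized forces on $\R^2$ produce a small stationary Navier-Stokes flow of size $|x|^{-1}$. To leading order the criterion is $|Z|\le\sqrt6\,|M|$, where $M$ is the torque and $Z$ is the stresslet of the force. Below the threshold the flow is asymptotic to a point vortex, on the threshold to a spiral flow, and above it no such flow exists. We also construct flows around radial flows of any amplitude outside a discrete set. If the circulation parameter exceeds $\sqrt{48}$, they form a two-parameter family with the same force and the same leading term at infinity.
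\end{abstract}

\section{Introduction}

A steady viscous flow filling the plane, with velocity $u$ and pressure $p$, is governed by
\begin{equation}\label{NS}
-\Delta u+u\cdot\nabla u+\nabla p=F,\qquad \nabla\cdot u=0\qquad\text{in }\R^2,
\end{equation}
where the force $F$ is given. Our subject is solutions with the scale-critical decay $u=O(|x|^{-1})$. For integrable $F$ they can exist only if $\int F\,dx=0$, as one sees by testing with divergence-free fields that are constant on large discs. Even under this condition, iteration of the Stokes solution operator loses a logarithm at each step.

In exterior domains, flows with a nonzero limit at infinity go back to Finn-Smith \cite{FS}. For the limit zero, Hillairet-Wittwer \cite{HW} solved the problem outside a disc near the vortex $\mu x^\perp/|x|^2$ with $|\mu|>\sqrt{48}$. Higaki \cite{Hi} and Guo-Hillairet \cite{GH} added a flux through the boundary, and \cite{GH} shows that a large flux causes non-uniqueness.

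On the whole plane, Yamazaki \cite{Ya} treated small forces with symmetries. Guillod-Wittwer \cite{GW18} found a two-parameter family of weak solutions, whose behavior at infinity is not known in general. Guillod-Korobkov-Ren \cite{GKR} obtained a solution tending to zero for every compactly supported force of mean zero, without a rate. Fujii proved ill-posedness in critical Besov spaces \cite{Fu24} and non-uniqueness in $L^2$ for a suitable small force in $\dot H^{-2}$ \cite{Fu26}.

Two works are closest to this one. Guillod \cite{Gu} showed that three moments of the force obstruct decay faster than $|x|^{-1}$. He removed one of them, the torque, by means of the vortex, and constructed small solutions under the two remaining compatibility conditions. His simulations show three regimes at zero net force: the vortex, the spiral solutions of Guillod-Wittwer \cite{GW15}, and a slowly decaying double wake. Maekawa-Tsurumi \cite{MT} obtained solutions of size $|x|^{-1}$ with neither symmetry nor compatibility conditions, for $F=\nabla^\perp(\phi_*+\varphi)$. There $\phi_*$ is small, radial and compactly supported, $\mu_*=(2\pi)^{-1}\int\phi_*\,dx\ne0$, and the proof requires $\varphi$ to be at most of order $\mu_*^6$.

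We improve the theorem of \cite{MT} in two ways. First, we drop the closeness to a radial force and give a necessary and sufficient condition for a small force to have a small solution of size $|x|^{-1}$, together with the asymptotics of that solution. Second, we drop the smallness and the compact support of $\phi_*$, at the price of a discrete set of amplitudes. The second result also gives smooth compactly supported forces with infinitely many solutions of size $|x|^{-1}$.

For the first result we regard $\log|x|$ as time and reduce \eqref{NS} to one complex ordinary differential equation. This is a center manifold reduction in the spirit of Kirchg\"assner \cite{Ki} and Vanderbauwhede-Iooss \cite{VI}, and we carry it out in full. The second result uses the exponents $\sqrt{n^2+in\mu}$ of \cite{HW} and the cancellation in the modes $\pm1$ observed in \cite{MT}, combined with Fredholm theory.

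Section 2 introduces the class of forces and states the theorems. Section 3 begins with an outline and then gives the proofs.

\section{Main results}

We identify $x$ with $z=x_1+ix_2$ and $u$ with $u_1+iu_2$. We write $x^\perp=(-x_2,x_1)$ and, following \cite{MT}, $\nabla^\perp=(\partial_2,-\partial_1)$. A \emph{solution} of \eqref{NS} is a continuous field $u$ that satisfies it in distributions for some $p$. If $F$ is locally H\"older continuous, interior regularity gives $u\in C^2$.

For $0<\alpha<1$ let $\Y_\alpha$ be the space of continuous $\Sigma:\R^2\to\R^{2\times2}$ with
\[
\|\Sigma\|:=\sup_x(1+|x|)^{2+\alpha}|\Sigma(x)|<\infty .
\]
We take $F=\dv\Sigma$, that is, $F_j=\sum_k\partial_k\Sigma_{jk}$. This includes every continuous $F$ of mean zero with $|F|\le\epsilon(1+|x|)^{-3-\alpha}$. Indeed, for a fixed $\eta\in C_c^\infty$ of integral one,
\[
\Sigma_{jk}(x)=-\int\eta(y)(x-y)_k\int_1^\infty F_j(y+s(x-y))\,s\,ds\,dy
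\]
satisfies $\dv\Sigma=F$ and $\|\Sigma\|\le C\epsilon$. Put
\begin{equation}\label{data}
\begin{gathered}
g:=\Sigma_{11}-\Sigma_{22}+i(\Sigma_{12}+\Sigma_{21}),\qquad \phi:=\tfrac12(\Sigma_{12}-\Sigma_{21}),\\
\mu(\Sigma):=\frac1{2\pi}\int\phi\,dx,\qquad \sigma(\Sigma):=-\frac1{4\pi}\int g\,dx .
\end{gathered}
\end{equation}
If $F=O(|x|^{-3-\alpha})$, then $4\pi\mu$ and $4\pi\sigma$ are the torque and the stresslet
\[
M:=\int(x_1F_2-x_2F_1)\,dx,\qquad Z:=\int(x_1+ix_2)(F_1+iF_2)\,dx .
\]
Finally, let $\rho_n(\mu):=\Re\sqrt{n^2+in\mu}-2$. It increases with $n\ge1$ and with $|\mu|$. We have $\rho_2(\mu)>0$ exactly when $\mu\ne0$, and $\rho_1(\mu)>0$ exactly when $|\mu|>\sqrt{48}$.

\begin{thm}\label{thm:1}
Let $0<\alpha<1$. There are constants $\varepsilon,\delta,C>0$, a map $\beta:\{\Sigma\in\Y_\alpha:\|\Sigma\|<\varepsilon\}\to\C$ with $\beta(0)=0$, and a continuous function $s_*\ge0$ defined near $0\in\R$, such that
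\begin{gather}
|\beta(\Sigma)-\beta(\Sigma')-\sigma(\Sigma-\Sigma')|\le C(\|\Sigma\|+\|\Sigma'\|)\|\Sigma-\Sigma'\|,\label{betaest}\\
\big|s_*(\mu)-\sqrt6\,|\mu|\big|\le C\mu^2,\label{sest}
\end{gather}
and the following holds. Let $\|\Sigma\|<\varepsilon$, $\mu=\mu(\Sigma)$ and $\beta=\beta(\Sigma)$. Then \eqref{NS} with $F=\dv\Sigma$ has a solution satisfying
\begin{equation}\label{small}
\sup_x|x||u(x)|\le\delta
\end{equation}
if and only if $|\beta|\le s_*(\mu)$. This solution is unique under \eqref{small}, and $|u|\le C\|\Sigma\|(1+|x|)^{-1}$. Moreover:

$(1)$ If $\beta=0$, then $|u-\mu x^\perp/|x|^2|\le C\|\Sigma\||x|^{-1-\alpha}$.

$(2)$ If $0<|\beta|<s_*(\mu)$, then $r^{1+\rho_2(\mu)}\sup_{|x|=r}|u-\mu x^\perp/|x|^2|$ lies between two positive constants for large $r$.

$(3)$ If $0<|\beta|=s_*(\mu)$, then $u=u_{\rm sp}+O(|x|^{-1-\alpha})$, where in polar coordinates
\[
u_{\rm sp}=\frac{e^{i\theta}}r\,\mathcal U(\theta-k\log r),\qquad k=\frac\mu4+O(|\mu|^3),\qquad
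\mathcal U(\theta)=i\mu+\Re(\beta e^{-2i\theta})+O(\mu^2).
\]
The field $u_{\rm sp}$ solves the unforced equations in $\R^2\setminus\{0\}$.
\end{thm}

The field $u_{\rm sp}$ is scale-invariant up to a rotation, so it is one of the spirals studied in \cite{GW15}. Case (1) corresponds to the compatibility conditions of \cite{Gu}. The criterion becomes explicit in the following situations.

\begin{cor}\label{cor:1}
Let $0<\alpha<1$.

$(1)$ Let $F$ be continuous, of mean zero and $O(|x|^{-3-\alpha})$, and let $\lambda>0$ be sufficiently small. If $|Z|<\sqrt6\,|M|$, the force $\lambda F$ has a solution $u=\frac{\lambda M}{4\pi}x^\perp/|x|^2+o(|x|^{-1})$. If $|Z|>\sqrt6\,|M|$, it has no solution satisfying \eqref{small}.

$(2)$ There is $C_1=C_1(\alpha)$ with the following property. If $\phi$ is continuous, $\epsilon:=\sup(1+|x|)^{2+\alpha}|\phi|\le1/C_1$ and $|\int\phi\,dx|>C_1\epsilon^2$, then $F=\nabla^\perp\phi$ has a solution $u=\mu x^\perp/|x|^2+o(|x|^{-1})$ with $\mu=(2\pi)^{-1}\int\phi\,dx$.

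$(3)$ Let $\psi\in C_c^\infty(\R^2;\R)$ with $\|\partial_1\psi\|_{L^2}\ne\|\partial_2\psi\|_{L^2}$. For $\phi=-\lambda\Delta\psi$ and small $\lambda>0$, the force $\nabla^\perp\phi$ has no solution satisfying \eqref{small}.
\end{cor}

For example, let $F(x)=(\eta(x-d)-\eta(x+d))f$ with vectors $d,f\neq0$. The threshold in (1) is reached when the sine of the angle between $d$ and $f$ has modulus $1/\sqrt6$. By continuity of $\beta$ and $s_*$, case (3) of Theorem \ref{thm:1} occurs between the two regimes. Part (2) of the corollary allows a non-radial part of order $|\mu|^{1/2}$, compared with $\mu^6$ in \cite{MT}. Part (3) shows that the condition $\mu\neq0$ cannot simply be omitted.

Our second theorem concerns radial flows of any size. Set
\[
\alpha_0(\mu):=\min\{1,\rho_2(\mu)\}\ \text{ if }|\mu|\le\sqrt{48},\qquad
\alpha_0(\mu):=\min\{1,\rho_1(\mu)\}\ \text{ if }|\mu|>\sqrt{48}.
\]

\begin{thm}\label{thm:2}
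There is an absolute constant $\delta_0>0$ with the following property. Let $\phi_*$ be real, radial, continuous and $O(|x|^{-2-\alpha_*})$ for some $\alpha_*>0$. Put $m_*(r):=\int_0^rs\phi_*(s)\,ds$, and assume $\mu_*:=m_*(\infty)\ne0$. Then there is a set $E\subset\R$, finite in every bounded interval and containing no $\lambda$ with $|\lambda|\sup|m_*|<\delta_0$, such that the following holds.

For $\lambda\notin E\cup\{0\}$ and $0<\alpha<\min\{\alpha_*,\alpha_0(\lambda\mu_*)\}$ there is $\varepsilon=\varepsilon(\phi_*,\lambda,\alpha)>0$ such that, for every $\Sigma\in\Y_\alpha$ with $\|\Sigma\|<\varepsilon$, the force $F=\lambda\nabla^\perp\phi_*+\dv\Sigma$ has a solution with
\begin{equation}\label{asy2}
u=(\lambda\mu_*+\mu(\Sigma))\frac{x^\perp}{|x|^2}+O(|x|^{-1-\alpha}).
\end{equation}
If $|\lambda\mu_*|>\sqrt{48}$, there is a continuous injective family of such solutions, parametrized by a disc in $\R^2$.
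\end{thm}

The existence theorem of \cite{MT} is recovered with $\lambda=1$, $\sup|m_*|<\delta_0$ and antisymmetric $\Sigma$. Taking $\phi_*\in C_c^\infty$ and $\Sigma=0$ gives the non-uniqueness announced in the introduction.

Two questions remain open here. Theorem \ref{thm:1} does not describe solutions that violate \eqref{small}, although for compactly supported forces above the threshold such solutions exist by \cite{GKR}. Also, we do not know whether $E$ can be nonempty.

\section{Proof}

\subsection{Outline}

Let $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. With the notation \eqref{data},
\[
\dv\Sigma=\partial g+\nabla^\perp\phi+\tfrac12\nabla\operatorname{tr}\Sigma .
\]
Applied to $u\otimes u$, this shows that $u\cdot\nabla u$ equals $\partial(u^2)$ up to a gradient, where $u^2$ is the complex square. So \eqref{NS} is the Stokes system with force $\partial(g-u^2)+\nabla^\perp\phi$.

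A field $2i\bar\partial\psi$ with real $\psi$ solves the Stokes system with force $\partial h$ exactly when $\Delta^2\psi=-2\Im\partial^2h$. The fundamental solution $\Gamma=|z|^2\log|z|/(8\pi)$ of $\Delta^2$ satisfies $\partial^2\Gamma=\bar z/(16\pi z)$. Hence the Stokes solutions for the forces $\partial h$ and $\nabla^\perp\phi$ are
\[
Th=-\frac1{8\pi}\Big(\frac1z*h+\frac z{\bar z^2}*\bar h\Big),\qquad B\phi=\frac i{2\pi}\,\frac1{\bar z}*\phi .
\]
They are the only ones tending to zero at infinity, since unforced Stokes flows are biharmonic.

We write $z=e^{t+i\theta}$ and set
\[
U:=\bar zu=r(u_r+iu_\theta),\qquad \G:=\bar z^2g,\qquad V:=\bar zB\phi,\qquad \T\G:=\bar z\,T(\bar z^{-2}\G).
\]
The vortex $\mu x^\perp/|x|^2$ becomes the constant $i\mu$, and $u=B\phi+T(g-u^2)$ becomes
\begin{equation}\label{IE}
U=V+\T(\G-U^2).
\end{equation}
Since $V-i\mu=\frac i{2\pi}\int\frac{\bar w\phi(w)}{\bar z-\bar w}\,dw$ and $\int|z-w|^{-1}|w|^{-1-\alpha}dw=c_\alpha|z|^{-\alpha}$, we have
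\begin{equation}\label{Vest}
|V|\ls\|\Sigma\|\min\{e^t,1\},\quad |V-i\mu|\ls\|\Sigma\|\min\{1,e^{-\alpha t}\},\quad
|\G|\ls\|\Sigma\|\min\{e^{2t},e^{-\alpha t}\}.
\end{equation}
Up to Section \ref{sec:pf1}, the constants in $\ls$ depend only on $\alpha$.

Substituting $w=z\xi$, $\xi=e^{s+i\vartheta}$, in the convolutions gives $\T=\T_{-\infty}$, where
\begin{gather*}
\T_\tau\G:=\cR\G-\Re\Big(e^{-2i\theta}\int_\tau^t\ell[\G]\,dt'\Big),\qquad
\ell[\G](t):=\frac1{4\pi}\int_0^{2\pi}\G(t,\theta)e^{2i\theta}d\theta,\\
\cR\G(t,\theta):=-\frac1{8\pi}\int_\R\int_0^{2\pi}\Big(k_1e^{2i\vartheta}\G(t+s,\theta+\vartheta)+k_2e^{-2i\vartheta}\overline{\G(t+s,\theta+\vartheta)}\Big)d\vartheta\,ds,\\
k_1:=\frac1{1-\xi}-1_{|\xi|<1},\qquad k_2:=\frac{1-\xi}{(1-\bar\xi)^2}-1_{|\xi|<1}.
\end{gather*}
These operators are real-linear. The operator $\cR$ is bounded on bounded functions, so the logarithmic loss comes only from the integral of $\ell$.

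The plan for Theorem \ref{thm:1} is as follows. After truncating the nonlinearity, \eqref{IE} is always uniquely solvable in a space of slowly growing functions. Its solution approaches an unforced solution, which is governed by an equation
\[
b'=\frac{i\mu}2b+\frac1{96}(|b|^2-6\mu^2)b+\dots
\]
The sign of $|b|^2-6\mu^2$ decides whether the truncation is ever reached. For Theorem \ref{thm:2} we keep the radial flow in the linear part and study each Fourier mode.

\subsection{Linear estimates for \eqref{IE}}

Let $\X^{a,c}$ be the Banach space of continuous functions on $\R\times(\R/2\pi\Z)$ with the norm $\sup|U|/w$, where $w=e^{at}$ for $t\le0$ and $w=e^{ct}$ for $t\ge0$. The Fourier modes of $U$ in $\theta$ are denoted by $U_n$.

\begin{prop}\label{prop:lin}
$(1)$ For $|a|,|c|<1$, $\cR$ is bounded on $\X^{a,c}$ and commutes with translations in $t$ and $\theta$. Its norm on the functions whose modes $|n|\le n_0$ vanish tends to zero as $n_0\to\infty$. On such a space, $\T$ is bounded if $a,c>0$, $\T_0$ is bounded if $a<0<c$, and $\T_\infty$ is bounded if $a,c<0$.

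$(2)$ Let $\G=c\,e^{\nu t+in\theta}$ with $c\in\C$. For $0<\Re\nu<1$,
\begin{equation}\label{symbol}
\T\G=\frac{\G}{4(n+2-\nu)}+\frac{(n+\bar\nu)\,\overline\G}{4(n-\bar\nu)(n+2-\bar\nu)} .
\end{equation}
For $|\Re\nu|<1$, $\cR\G$ is given by the same formula if $n\ne0,-2$, and by $\overline\G/(4+2\bar\nu)$ if $n=-2$. For $\G$ independent of $\theta$,
\begin{equation}\label{radial}
\ell[\G]=0,\qquad\cR\G=\frac i2\int_0^\infty e^{-2s}\,\Im\G(t+s)\,ds .
\end{equation}

$(3)$ A function $U\in\X^{2/3,0}$ solves \eqref{IE} if and only if $u=U/\bar z$ extends to a solution of \eqref{NS}. In that case $(1+|x|)|u|\ls\|\Sigma\|+\|U\|_{\X^{2/3,0}}+\|U\|_{\X^{2/3,0}}^2$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
(1) We have $|k_j|\le C\min\{1,|\xi|\}/|1-\xi|$. Thus $k_je^{\kappa|s|}$ is integrable in $(s,\vartheta)$ for $\kappa=\max\{|a|,|c|\}<1$. Since $w(t+s)\le e^{\kappa|s|}w(t)$, $\cR$ is bounded. In this weighted $L^1$ norm the kernels can be approximated by trigonometric polynomials in $\vartheta$, and these annihilate high modes. The bounds for $\T_\tau$ follow from $|\int_\tau^tw|\le Cw(t)$ in each of the three cases.

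(2) Since $\bar\partial=(2\bar z)^{-1}(\partial_t+i\partial_\theta)$, the function $q=\G/(4(n-\nu)(n+2-\nu))$ satisfies $16\bar\partial^2q=\bar z^{-2}\G$. This holds across the origin because $\Re\nu>0$. Hence $\psi=-2\Im q$ is a stream function for the force $\partial(\bar z^{-2}\G)$, and its velocity tends to zero at infinity. Therefore
\[
\T\G=i(\partial_t+i\partial_\theta)\psi=(n-\nu)q+(n+\bar\nu)\bar q,
\]
which is \eqref{symbol}. For $0<\Re\nu<1$ we have $\cR\G=\T\G$ if $n\neq-2$, and $\cR\G=\T\G+\Re(\G/(2\nu))$ if $n=-2$. The coefficients of $\G$ and $\overline\G$ in $\cR\G$ are holomorphic in $\nu$ and $\bar\nu$, respectively, for $|\Re\nu|<1$. So the formulas extend to this strip. For $n=0$ they agree with \eqref{radial} on exponentials, which determines the convolution kernels.

(3) We have $|u|^2\le\|U\|^2\min\{|x|^{-2/3},|x|^{-2}\}$. Hence $v=B\phi+T(g-u^2)$ is continuous on $\R^2$, is bounded by $C(\|\Sigma\|+\|U\|^2)$, and tends to zero at infinity. It is the unique decaying Stokes solution with force $\partial(g-u^2)+\nabla^\perp\phi$. So $u$ solves \eqref{NS} exactly when $u=v$.
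\end{proof}

\subsection{The reduced equation}

Put $\gamma:=\alpha/4$ and $\cZ_j:=\X^{-j\gamma,j\gamma}$ for $j=1,2,3$, with norms $\|\cdot\|_j$. Fix a smooth real function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\N(U):=\chi(|U|/\delta_1)U^2$. With an absolute constant $C_0$,
\begin{equation}\label{Nest}
|D\N(U)|\le C_0\min\{\delta_1,|U|\},\qquad|D^2\N|\le C_0,\qquad|D(\N(U)-U^2)|\le C_0\delta_1^{-1}|U|^2 .
\end{equation}
We fix $\delta_1=\delta_1(\alpha)>0$ so that
\begin{equation}\label{quarter}
C_0\delta_1\|\T_\tau\|\le\tfrac14
\end{equation}
for $\T$ on $\X^{2/3,\gamma}$, for $\T_0$ on $\cZ_1$ and $\cZ_2$, and for $\T_\infty$ on $\X^{-\gamma,-\alpha}$ and $\X^{-\gamma,\gamma-\alpha}$.

By \eqref{quarter}, for every $(\mu,\beta)\in\R\times\C$ the equation
\begin{equation}\label{CM}
U=L-\T_0\N(U),\qquad L:=i\mu+\Re(\beta e^{-2i\theta}),
\end{equation}
has a unique solution $U^{\mu,\beta}\in\cZ_1$, which is Lipschitz continuous in $(\mu,\beta)$. By \eqref{radial}, $U^{\mu,0}=i\mu$. We define the Lipschitz function
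\[
H(\mu,\beta):=\ell[\N(U^{\mu,\beta})](0).
\]
Rotating \eqref{CM} and using uniqueness, we get
\begin{equation}\label{rot}
U^{\mu,e^{2i\vartheta}\beta}(t,\theta)=U^{\mu,\beta}(t,\theta-\vartheta),\qquad H(\mu,e^{2i\vartheta}\beta)=e^{2i\vartheta}H(\mu,\beta).
\end{equation}

\begin{prop}\label{prop:red}
$(1)$ Let $b'=H(\mu,b)$ and $b(0)=\beta$. Then $U^{\mu,\beta}(t,\theta)=U^{\mu,b(t)}(0,\theta)$ and
\begin{equation}\label{size}
\tfrac23|b(t)|\le\sup_\theta|U^{\mu,\beta}(t,\theta)-i\mu|\le\tfrac43|b(t)| .
\end{equation}

There is $\varrho_0=\varrho_0(\alpha)>0$ such that the following also hold for $|\mu|\le\varrho_0/6$.

$(2)$ For $s,s'\in[0,\varrho_0]$,
\begin{equation}\label{cubic}
H(\mu,s)=\frac{i\mu}2s+\frac s{96}(s^2-6\mu^2)+e(\mu,s),
\end{equation}
where $e(\mu,0)=0$ and $|e(\mu,s)-e(\mu,s')|\ls(|\mu|+s+s')^3|s-s'|$.

$(3)$ There is a continuous $s_*(\mu)\in[2|\mu|,3|\mu|]$ satisfying \eqref{sest} such that $h(s):=\Re H(\mu,s)$ is negative on $(0,s_*)$, zero at $s_*$, and positive on $(s_*,\varrho_0]$.

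$(4)$ If $\mu\ne0$, then $\rho_2(\mu)\le\gamma$ and $h(s)=-\rho_2(\mu)s+O(s^2)$ as $s\to0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:red}]
(1) Let $U=U^{\mu,\beta}$ and $b(t):=\beta+\int_0^t\ell[\N(U)]\,dt'$. Then \eqref{CM} reads
\[
U=i\mu+\Re(be^{-2i\theta})-\cR\N(U),\qquad b'=\ell[\N(U)].
\]
This system is invariant under translations in $t$. By uniqueness in $\cZ_1$, we get $U(\cdot+t,\cdot)=U^{\mu,b(t)}$, and hence $b'=H(\mu,b)$. Comparing $U$ with $U^{\mu,0}=i\mu$ and using \eqref{quarter}, we find $\|U-i\mu\|_1\le\frac43|\beta|$ and $\|U-L\|_1\le\frac13|\beta|$. This gives \eqref{size} at $t=0$, and then for all $t$.

(2) Let $\varrho=|\mu|+s+s'$ and $d=|s-s'|$. We denote by $[\![\cdot]\!]$ the difference of a quantity at $\beta=s$ and at $\beta=s'$. We know that $\|U\|_1\ls\varrho$ and $\|[\![U]\!]\|_1\ls d$. By \eqref{Nest} and \eqref{CM},
\begin{equation}\label{second}
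\|U-L\|_2\ls\varrho^2,\qquad\|[\![U-L]\!]\|_2\ls\varrho d .
\end{equation}
Write $U=L+L_2+L_3$, where
\[
L_2:=-\T_0(L^2),\qquad L_3:=-\T_0\big(\N(U)-U^2+(U-L)(U+L)\big).
\]
Since $3\gamma<1$, $\T_0$ is bounded on $\cZ_3$. So \eqref{Nest} and \eqref{second} give $\|L_3\|_3\ls\varrho^3$ and $\|[\![L_3]\!]\|_3\ls\varrho^2d$. For small $\varrho_0$ we have $\N(U)=U^2$ at $t=0$. Therefore
\[
H(\mu,s)=\ell[L^2+2LL_2](0)+e(\mu,s),\qquad|[\![e]\!]|\ls\varrho^3d .
\]

It remains to compute the main term. We have $L=i\mu+s\cos2\theta$ and
\[
L^2=\tfrac12s^2-\mu^2+\tfrac14s^2(e^{4i\theta}+e^{-4i\theta})+i\mu s(e^{2i\theta}+e^{-2i\theta}).
\]
By Proposition \ref{prop:lin} (2) with $\nu=0$, $\cR$ annihilates real constants, and
\[
\cR e^{4i\theta}=\tfrac1{12}\cos4\theta,\quad\cR e^{-4i\theta}=-\tfrac14\cos4\theta,\quad
\cR(ie^{2i\theta})=-\tfrac18\sin2\theta,\quad\cR(ie^{-2i\theta})=-\tfrac i4e^{2i\theta}.
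\]
Hence
\[
L_2(0,\theta)=-\cR(L^2)=\frac{s^2}{24}\cos4\theta-\frac{\mu s}8\sin2\theta+\frac{i\mu s}4\cos2\theta .
\]
Using $\ell[\cos2\theta]=1/4$ and $\ell[\sin2\theta]=i/4$, we obtain
\[
\ell[L^2]=\frac{i\mu s}2,\qquad\ell[2LL_2](0)=\frac{s^3}{96}+\frac{\mu^2s}{16}-\frac{\mu^2s}8 .
\]
This is \eqref{cubic}, and $e(\mu,0)=0$ because $H(\mu,0)=0$.

(3) By (2), $|e(\mu,s)|\ls(|\mu|+s)^3s$. We have $s^2-6\mu^2\le-2\mu^2$ for $s\le2|\mu|$, and $s^2-6\mu^2\ge s^2/3$ for $s\ge3|\mu|$. So, for small $\varrho_0$, $h$ is negative in the first range and positive in the second, as long as $0<s\le\varrho_0$. If $\mu=0$, we take $s_*=0$. Otherwise, on $[2|\mu|,3|\mu|]$ the polynomial $s(s^2-6\mu^2)/96$ has slope at least $\mu^2/16$, while $e$ has Lipschitz constant $O(|\mu|^3)$. Thus $h$ is strictly increasing there and has exactly one zero $s_*$. It satisfies $|s_*^2-6\mu^2|\ls|\mu|^3$, which gives \eqref{sest}. Continuity follows from the uniqueness of the zero and the continuity of $H$.

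(4) Let $\nu:=2-\sqrt{4+2i\mu}$, so that $\nu(\nu-4)=2i\mu$ and $\Re\nu=-\rho_2(\mu)$. For small $\varrho_0$ we have $|\nu|\le\gamma$. For $c\in\C$ put
\[
W:=-\frac{c\,e^{\nu t+2i\theta}}{\nu+2}+\frac{\bar c\,e^{\bar\nu t-2i\theta}}{\bar\nu-2},\qquad
b:=-\frac{\bar c\,(\bar\nu-4)}{2(\bar\nu-2)}e^{\bar\nu t}.
\]
Then $b'=\ell[2i\mu W]$ and $W=\Re(be^{-2i\theta})-\cR(2i\mu W)$. By Proposition \ref{prop:lin} (2), the modes $2$ and $-2$ of the latter equation are the identities
\[
-\frac1{\nu+2}=-\frac{\nu-4}{4(\nu-2)}-\frac\nu{4(\nu+2)}+\frac{\nu(\nu-4)}{2(\nu^2-4)},\qquad
\frac1{\nu-2}=-\frac{\nu-4}{4(\nu-2)}+\frac\nu{4(\nu-2)} .
\]
Choose $c$ so that $b(0)=s$. Then $\|W\|_1\ls s$. For $|\mu|<\delta_1$, \eqref{Nest} gives $\N(i\mu+W)=-\mu^2+2i\mu W+O(|W|^2)$. So $i\mu+W$ solves \eqref{CM} up to an error $O(s^2)$ in $\cZ_2$. By \eqref{quarter} on $\cZ_2$, we get $\|U^{\mu,s}-i\mu-W\|_2\ls s^2$. Consequently $H(\mu,s)=b'(0)+O(s^2)=\bar\nu s+O(s^2)$.
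\end{proof}

\subsection{Solution map for the truncated problem}

By \eqref{Vest} and \eqref{quarter}, for every $\Sigma\in\Y_\alpha$ the equation
\begin{equation}\label{TE}
U=V+\T(\G-\N(U))
\end{equation}
has a unique solution $U\in\X^{2/3,\gamma}$. The map $\Sigma\mapsto U$ is Lipschitz and sends $0$ to $0$. We now attach an unforced solution to $U$.

\begin{prop}\label{prop:shadow}
There is a map $\beta:\Y_\alpha\to\C$ with $\beta(0)=0$, satisfying \eqref{betaest}, such that the solution of \eqref{TE} obeys
\begin{equation}\label{shadow}
\|U-U^{\mu(\Sigma),\beta(\Sigma)}\|_{\X^{-\gamma,-\alpha}}\ls\|\Sigma\| .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Let $\mu=\mu(\Sigma)$. By \eqref{Vest} and \eqref{quarter}, the equation
\begin{equation}\label{Weq}
W=i\mu-V-\T_\infty(\G+Q),\qquad Q:=\N(U+W)-\N(U),
\end{equation}
has a unique solution $W\in\X^{-\gamma,-\alpha}$, with norm $\ls\|\Sigma\|$. Add \eqref{TE} and \eqref{Weq}, and express $\T$ and $\T_\infty$ through $\T_0$. Since $\int_\R\ell[\G]\,dt=-\sigma(\Sigma)$, we find that $U+W\in\cZ_1$ solves \eqref{CM} with
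\begin{equation}\label{betadef}
\beta=\beta(\Sigma):=\sigma(\Sigma)+\int_{-\infty}^0\ell[\N(U)]\,dt-\int_0^\infty\ell[Q]\,dt .
\end{equation}
Hence $U+W=U^{\mu,\beta}$, which proves \eqref{shadow}.

Let primes refer to $\Sigma'$, and put $\epsilon=\|\Sigma\|+\|\Sigma'\|$ and $d=\|\Sigma-\Sigma'\|$. By \eqref{Nest},
\[
|Q-Q'|\le C_0\min\{\delta_1,|U|+|W|+|W'|\}\,|W-W'|+C_0|W'||U-U'| .
\]
The last term has norm $\ls\epsilon d$ in $\X^{-\gamma,\gamma-\alpha}$. Subtracting the two equations \eqref{Weq} and using \eqref{quarter} in this space, we get $\|W-W'\|_{\X^{-\gamma,\gamma-\alpha}}\ls d$, provided $\epsilon\le2$. Hence
\[
|Q-Q'|\ls\epsilon d\,e^{(2\gamma-\alpha)t}\quad(t\ge0),\qquad|\N(U)-\N(U')|\ls\epsilon d\,e^{4t/3}\quad(t\le0).
\]
As $2\gamma<\alpha$, inserting these bounds in \eqref{betadef} gives \eqref{betaest} for $\|\Sigma\|,\|\Sigma'\|\le1$. This is the only range in which we assert and use it.
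\end{proof}

\subsection{Proof of Theorem \ref{thm:1} and Corollary \ref{cor:1}}\label{sec:pf1}

Put $\delta:=\min\{\delta_1,\varrho_0/3\}$. We have $|\mu|+|\beta|\ls\|\Sigma\|$, so we can take $\varepsilon\le1$ such that $|\mu|\le\varrho_0/6$ and $|\beta|<\varrho_0$. Let $U$ solve \eqref{TE}, let $b$ be as in Proposition \ref{prop:red} (1), and let $s(t)=|b(t)|$. By \eqref{rot},
\begin{equation}\label{sode}
s'=h(s),\qquad s(0)=|\beta| .
\end{equation}

\emph{Step 1: Uniqueness and non-existence.} Let $u$ be a solution satisfying \eqref{small}. Then $\bar zu\in\X^{2/3,0}$ solves \eqref{IE}. It also solves \eqref{TE}, because $|\bar zu|\le\delta_1$. Hence $\bar zu=U$, which proves uniqueness.

Suppose that $|\beta|>s_*(\mu)$. By Proposition \ref{prop:red} (3), the solution of \eqref{sode} passes $\varrho_0$ in finite time and cannot return. Then \eqref{size} and \eqref{shadow} give
\[
\liminf_{t\to\infty}\sup_\theta|U(t,\theta)|\ge\tfrac23\varrho_0-|\mu|\ge\tfrac12\varrho_0>\delta .
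\]
So no solution satisfies \eqref{small}.

\emph{Step 2: Existence.} If $|\beta|\le s_*(\mu)$, then $s(t)\le|\beta|$ for $t\ge0$. By \eqref{size} and \eqref{shadow}, $|U|\ls\|\Sigma\|$ for $t\ge0$. Thus $\|U\|_{\X^{2/3,0}}\ls\|\Sigma\|$. After decreasing $\varepsilon$ we have $|U|\le\delta$, so $\N(U)=U^2$. Proposition \ref{prop:lin} (3) gives the solution and its bound.

\emph{Step 3: Asymptotics.} If $\beta=0$, then $U^{\mu,\beta}=i\mu$. So (1) follows from \eqref{shadow}.

If $0<|\beta|<s_*(\mu)$, then $\mu\neq0$ and $s(t)$ decreases to $0$. By Proposition \ref{prop:red} (4), $s'/s=-\rho_2(\mu)+O(s)$. Hence $s$ decays exponentially and is integrable on $(0,\infty)$, so $e^{\rho_2(\mu)t}s(t)$ has a positive limit. Since $\rho_2(\mu)<\alpha$, (2) follows from \eqref{size} and \eqref{shadow}.

If $0<|\beta|=s_*(\mu)$, then $b(t)=\beta e^{2ikt}$, where $2k=\Im H(\mu,s_*)/s_*=\mu/2+O(|\mu|^3)$ by \eqref{cubic}. By \eqref{rot} and Proposition \ref{prop:red} (1),
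\[
U^{\mu,\beta}(t,\theta)=\mathcal U(\theta-kt),\qquad\mathcal U:=U^{\mu,\beta}(0,\cdot).
\]
The expansion of $\mathcal U$ follows from \eqref{second}, and $u-u_{\rm sp}$ is bounded by \eqref{shadow}. For $R_j=e^{2\pi j/|k|}$ we have $R_ju(R_jx)\to u_{\rm sp}(x)$ and $R_j^2\Sigma(R_jx)\to0$, locally uniformly in $x\ne0$. Hence $u_{\rm sp}$ solves the unforced equations there. This proves Theorem \ref{thm:1}.

\emph{Step 4: The corollary.} In (1), we have $4\pi\beta=\lambda Z+O(\lambda^2)$ and $4\pi s_*=\sqrt6\,\lambda|M|+O(\lambda^2)$. In (2), take $\Sigma$ antisymmetric. Then $\sigma=0$ and $|\beta|\ls\epsilon^2$, while $s_*\ge2|\mu|$. Both parts now follow from the theorem.

In (3), we have $g=0$ and $\mu=0$. If a solution satisfying \eqref{small} exists, then $\beta=0$ and $|u|\le C\lambda(1+|x|)^{-1-\alpha}$. Also $U+W=U^{0,0}=0$, so $Q=-U^2$, and \eqref{betadef} becomes $\int u^2dx=0$. On the other hand, with $v=\nabla^\perp\psi$,
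\[
u-\lambda v=-T(u^2)=O\big(\lambda^2(1+|x|)^{-1}\big).
\]
Hence $\int u^2dx=\lambda^2\int v^2dx+O(\lambda^3)$. This is a contradiction for small $\lambda$, because $\Re\int v^2dx=\|\partial_2\psi\|_{L^2}^2-\|\partial_1\psi\|_{L^2}^2\ne0$. \qed

\subsection{Linearization around a radial flow}

Let $\phi_*$ be as in Theorem \ref{thm:2}. Put $m(t):=\lambda m_*(e^t)$, so that $\bar zB(\lambda\phi_*)=im(t)$.

We use two standard facts. In them, $\X^{a,c}$ denotes the corresponding space of vector functions of $t$.

(F1) Let $A(t)$ be a continuous square matrix with limits $A_\pm$ at $\pm\infty$. Suppose that no eigenvalue of $A_-$ has real part $a$, and no eigenvalue of $A_+$ has real part $c$. Then $\partial_t-A:\{y:y,y'\in\X^{a,c}\}\to\X^{a,c}$ is Fredholm, with index
\[
\#\{\nu\in\operatorname{spec}A_-:\Re\nu>a\}-\#\{\nu\in\operatorname{spec}A_+:\Re\nu>c\},
\]
counted with multiplicity. Its kernel does not change while $c$ moves without meeting the real part of an eigenvalue of $A_+$. After conjugation by a smooth weight, the first assertion is \cite[Lemma 4.2]{Pa} together with the roughness of exponential dichotomies \cite{Co}. The second holds because the stable subspaces at $+\infty$ are nested and have the same dimension.

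(F2) Suppose that a family of operators is affine in $\lambda$, Fredholm on an open interval, and surjective at one point of it. Then it is surjective outside a set with no accumulation point in the interval \cite[Section XI.8]{GGK}.

\begin{prop}\label{prop:rad}
There are $\delta_0$ and $E$ as in Theorem \ref{thm:2} such that the following holds for $\lambda\notin E\cup\{0\}$, $0<\alpha<\alpha_0(\lambda\mu_*)$ and $\X:=\X^{2/3,-\alpha}$. There is a bounded real-linear operator $\cS:\X\to\X$ such that $W=\cS\G$ solves
\begin{equation}\label{LE}
W=\T(\G-2imW)
\end{equation}
for every $\G\in\X$. If $|\lambda\mu_*|>\sqrt{48}$, there is also a real two-dimensional space $\K\subset\X$ of solutions of \eqref{LE} with $\G=0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:rad}]
\emph{Step 1: Reduction to ordinary differential equations.} The operator $\T$ preserves each pair of modes $\pm n$. For $n\ge1$ and $\G\in\X^{2/3,2/3}$, put $G_+=\G_n$ and $G_-=\overline{\G_{-n}}$, and consider
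\begin{equation}\label{sys}
\begin{gathered}
y_1'=-ny_1-\Xi,\qquad y_2'=ny_2+\Xi,\qquad\Xi:=y_3+y_4+\tfrac14(G_+-G_-),\\
y_3'=(2+n)y_3+\tfrac{n+1}2G_+,\qquad y_4'=(2-n)y_4+\tfrac{n-1}2G_- .
\end{gathered}
\end{equation}
This triangular system has a unique solution in $\X^{2/3,2/3}$. For $n=1$ it has $y_4=0$, and we delete $y_4$ from the system. This is the form that the cancellation of \cite{MT} takes here.

We claim that $y_1=(\T\G)_n$ and $y_2=\overline{(\T\G)_{-n}}$. Both sides are convolutions of $(G_+,G_-)$ with kernels integrable against $e^{-2t/3}$. So it suffices to take $G_\pm=c_\pm e^{\nu t}$ with $\Re\nu=2/3$. Then \eqref{sys} gives
\[
\Xi=\frac{(\nu+n)G_+}{4(\nu-n-2)}-\frac{(\nu-n)G_-}{4(\nu+n-2)},\qquad y_1=-\frac\Xi{\nu+n},\qquad y_2=\frac\Xi{\nu-n},
\]
in agreement with \eqref{symbol}.

To pass to \eqref{LE}, we replace $G_+$ by $G_+-2imy_1$ and $G_-$ by $G_-+2imy_2$. Thus the modes $\pm n$ of \eqref{LE} are equivalent to a system
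\[
\cL_{n,\lambda}y:=y'-A_n(m(t))y=C_n(G_+,G_-),
\]
where $C_n$ is a constant matrix and $A_n(m)$ is affine in $m$. Eliminating $y$ in favor of $\Xi$, we find that $\det(\nu-A_n(m))$ equals $\det(\nu-A_n(0))$ times
\[
1-im\Big(\frac{n+1}{(\nu-n-2)(\nu+n)}+\frac{n-1}{(\nu+n-2)(\nu-n)}-\frac n{\nu^2-n^2}\Big)=1-\frac{inm}{(\nu-2)^2-n^2}.
\]
Hence the real parts of the eigenvalues of $A_n(m)$ are
\[
-n,\ \ -\rho_n(m),\ \ n,\ \ 4+\rho_n(m)\quad(n\ge2),\qquad\qquad-1,\ \ -\rho_1(m),\ \ 4+\rho_1(m)\quad(n=1).
\]
We apply (F1) with $a=2/3$, $A_-=A_n(0)$ and $A_+=A_n(\mu)$, where $\mu:=\lambda\mu_*$. For every $n\ge1$, exactly two eigenvalues of $A_-$ have real part greater than $a$.

\emph{Step 2: The case $n\ge2$.} For $c=2/3$, the index of $\cL_{n,\lambda}$ is zero for all real $\lambda$, and $\cL_{n,0}$ is invertible. By (F2), the set $E_n$ where it is not invertible is locally finite. Let $\lambda\notin E_n$ and $c=-\alpha$. Since $\alpha<\min\{1,\rho_2(\mu)\}\le\rho_n(\mu)$, the index is still zero and the kernel is trivial. So $\cL_{n,\lambda}$ is invertible.

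\emph{Step 3: The case $n=1$.} First let $c=-1/2$. The index is zero on the open interval where $\rho_1(\lambda\mu_*)<1/2$. At $\lambda=0$ the exponents are $-1,1,3$, so the kernel is trivial. By (F2), the operator is invertible for $|\mu|\le\sqrt{48}$ outside a finite set $E_1$. For these $\mu$ we have $\rho_1(\mu)\le0$, so both $-1/2$ and $-\alpha$ lie in the gap $(-1,-\rho_1(\mu))$. By (F1), invertibility also holds for $c=-\alpha$.

Next let $c=2$. The index is one for all real $\lambda$. At $\lambda=0$ the kernel is spanned by the solution with exponent $1$, so the operator is surjective. By (F2), it is surjective for $|\mu|>\sqrt{48}$ outside a locally finite set $E_1'\subset\{|\lambda\mu_*|>\sqrt{48}\}$. For these $\mu$ we have $\alpha<\min\{1,\rho_1(\mu)\}$, so $2$ and $-\alpha$ lie in the same gap. Hence, for $c=-\alpha$, the operator has index one and a kernel of complex dimension one. It is therefore surjective.

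A nonzero kernel element of any $\cL_{n,\lambda}$ in $\X^{2/3,2/3}$ has $(y_1,y_2)\ne0$. Otherwise it would solve \eqref{sys} with $G_\pm=0$, and so vanish. Thus the kernel just found gives the space $\K$.

\emph{Step 4: The exceptional set.} Let $E:=E_1'\cup\bigcup_{n\ge1}E_n$. If $\lambda\in E_n$, there is a nonzero $W\in\X^{2/3,2/3}$, consisting of the modes $\pm n$, with $W=-\T(2imW)$. Hence
\[
1\le2|\lambda|\sup|m_*|\cdot\tau_n,
\]
where $\tau_n$ is the norm of $\T$ on these modes in $\X^{2/3,2/3}$. For $n\ge3$ we have $\T=\cR$ on these modes, so $\tau_n\to0$ by Proposition \ref{prop:lin} (1). Therefore each bounded interval meets only finitely many $E_n$, and $E$ is locally finite. The same inequality shows that we can take $\delta_0:=\min\{1,(2\sup_n\tau_n)^{-1}\}$.

\emph{Step 5: The operator $\cS$.} Choose $n_0\ge2$ so that $\T=\cR$ has norm at most $(4\sup|m|)^{-1}$ on the functions in $\X$ whose modes $|n|\le n_0$ vanish. On this subspace \eqref{LE} is solved by a Neumann series. For $1\le n\le n_0$ we use bounded right inverses of $\cL_{n,\lambda}$ from Steps 2 and 3. For the mode $0$ we take $W=\cR\G$. By \eqref{radial}, $imW$ is then real, so $\T(imW)=0$. The sum of these finitely many bounded operators is $\cS$.
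\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Let $V$ and $\G$ be associated with $\Sigma$ as before. Put $m_1(t):=\mu(\Sigma)\min\{e^t,1\}$ and $V_1:=V-im_1$. By \eqref{Vest}, the norms of $V_1$ and $\G$ in $\X=\X^{2/3,-\alpha}$ are at most $C\|\Sigma\|$. We look for a solution of $U=im+V+\T(\G-U^2)$ in the form
\[
U=i(m+m_1)+V_1+W,\qquad W\in\X .
\]
By \eqref{radial}, $\T((m+m_1)^2)=0$. So the equation is
\[
W=\T\big(\mathcal F(W)-2imW\big),\qquad
\mathcal F(W):=\G-2imV_1-2im_1(V_1+W)-(V_1+W)^2 .
\]
Set $\K=\{0\}$ if $|\lambda\mu_*|\le\sqrt{48}$. By Proposition \ref{prop:rad}, it suffices to solve
\begin{equation}\label{FP}
W=K+\cS\mathcal F(W),\qquad K\in\K .
\end{equation}
The space $\X$ is a Banach algebra, and $m$ is bounded. Hence $\|\mathcal F(0)\|_\X\le C\|\Sigma\|$ for $\|\Sigma\|\le1$, and $\mathcal F$ has Lipschitz constant at most $C(\|\Sigma\|+R)$ on the ball of radius $R$. Fix a small $R$. If $\|K\|_\X\le R/4$ and $\|\Sigma\|$ is small enough, the right side of \eqref{FP} is a contraction of this ball. Its fixed point depends continuously on $K$. Different $K$ give different fixed points, since $K=W-\cS\mathcal F(W)$.

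Finally, $U\in\X^{2/3,0}$, so $u=U/\bar z$ solves \eqref{NS} by Proposition \ref{prop:lin} (3). Since $V_1+W=O(e^{-\alpha t})$ and $m-\lambda\mu_*=O(e^{-\alpha_*t})$ as $t\to\infty$, it satisfies \eqref{asy2}. \qed

\end{document}
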